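\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newenvironment{Prf}{\noindent\textbf{Proof.}}{\hfill $\Box$ \medskip}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}
\title{Green Functions and Macdonald Positivity\\ for All Reflection Groups}
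\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lusztig--Shoji algorithm for Green functions can be run for any complex
reflection group, and so can its two-parameter refinement, which defines the
Macdonald polynomials. Positivity of the results has been known only for
special classes of groups.

We prove it for every complex reflection group, in one and in two parameters,
when the characters are ordered by a self-adjoint central combination of
reflections. The proof is uniform and takes place in finite-dimensional vector
spaces. For symmetric groups it is a short proof of Haiman's positivity theorem.
\end{abstract}

\section{Introduction}\label{secIntro}

Let $\bG$ be a connected reductive group over a finite field, with Weyl group
$W$. The Green functions of the finite group $G(q)$ are the restrictions of the
Deligne--Lusztig characters~\cite{DL76} to unipotent elements. They are computed
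by the Lusztig--Shoji algorithm~\cite[\S24]{CSV}, which factorizes a matrix built
from the character table of $W$ into block triangular matrices. The blocks and
their order come from the Springer correspondence, so they depend on the
characteristic. The last cases, the groups $E_8(q)$ in characteristic $2$, $3$
and $5$, were settled by L\"ubeck~\cite{Lue24}; for generalized Green functions
see~\cite{LSh24}.

Nothing in the algorithm explains why it returns polynomials with non-negative
coefficients. The known explanation is geometric and needs the group $\bG$.
Geck and Malle~\cite{GM99} ran the algorithm with Lusztig's families as blocks.
This version does not see the characteristic, and it also works for complex
reflection groups. They conjectured that the results are again polynomials and
checked this in many cases. Shoji treated the classical Weyl groups~\cite{Sh00}
and developed versions with one and two parameters for imprimitive reflection
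groups~\cite{Sh01,Sh03}. Positivity is known for some of these functions, see
for example~\cite{FI18}. Kato~\cite{Ka15} reformulated the algorithm in terms of
graded modules.

For the symmetric group the two-parameter version gives Macdonald's polynomials
$K_{\lambda\mu}(q,t)$~\cite[Ch.~VI]{Ma95}. Their positivity is a theorem of
Haiman~\cite{Ha01}, which Bezrukavnikov and Finkelberg~\cite{BF14} extended to
the groups $G(e,1,n)$. Both proofs use a symplectic resolution of
$(V\oplus V^*)/W$, where $V$ is the reflection representation. Among the other
irreducible reflection groups only $G_4$ has such a resolution~\cite{Be09}.
Losev~\cite{Lo21} has constructed analogues of Haiman's Procesi bundle on
singular partial resolutions.

In this paper we prove positivity for all complex reflection groups at once.
Order $\Irr(W)$ by the eigenvalues of a self-adjoint central element
$z=\sum c(s)s$, the sum being over the reflections. For every $E\in\Irr(W)$ we
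construct a finite-dimensional bigraded $W$-module whose character $H_E(q,t)$
has constant term $E$ and satisfies Macdonald's two triangularity conditions:
\[
\begin{array}{l}
\det(1-qw)\,H_E(w) \textrm{ involves only characters above or equivalent to } E,\\
\det(1-tw)\,H_E(w) \textrm{ involves only characters below or equivalent to } E.
\end{array}
\]
The $H_E$ span all solutions of these conditions, and the $H_E(q,0)$ are the
output of the Lusztig--Shoji algorithm. The precise statement is
Theorem~\ref{thm}. As far as we know, no such theorem in two parameters was
available for the exceptional Weyl groups, and no uniform theorem in one
parameter for complex reflection groups.

Our modules are the simple modules of the restricted rational Cherednik algebra.
For symmetric groups Gordon~\cite{Go03} showed that their graded characters are
given by the $K_{\lambda\mu}(q,q)$. The task is to find a second grading. We
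choose a Kempf--Ness inner product~\cite{KN79,Ki94} and replace the generators of
the algebra by combinations of them and their adjoints. A trace identity shows
that the new operators commute.

This is a hyperk\"ahler rotation. On the level of quiver varieties such rotations
were used for $G(e,1,n)$ in~\cite{Go08}; here no variety is needed. Our trace
identity is a finite-dimensional analogue of Verbitsky's argument for
hyperholomorphic bundles~\cite{Ve96}. The second grading is obtained from a
circle action, as in Simpson's work on Higgs bundles~\cite{Si92}. The two facts
on Koszul complexes in Section~\ref{secKos} are known in the language of Dirac
cohomology~\cite{Ci16}.

\section{Notations}\label{secNot}

Let $V$ be a complex vector space of dimension $n$ and $W\subset\GL(V)$ a finite
group. The case of interest is that $W$ is generated by reflections, but we will
not use this. We fix a $W$-invariant Hermitian inner product on $V$ and an
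orthonormal basis $v_1,\ldots,v_n$, and we write $wv_i=\sum_j w_{ji}v_j$. We do
not distinguish between a $W$-module and its character. From now on $q$ and $t$
are indeterminates, and $\N=\{0,1,2,\ldots\}$.

Let $\mathcal S$ be the set of reflections in $W$, that is of elements $s$ such
that $1-s$ has rank one. We fix a function $c:\mathcal S\to\C$ which is constant
on conjugacy classes and satisfies $c(s^{-1})=\overline{c(s)}$. We put
\[
z=\sum_{s\in\mathcal S}c(s)\,s,\qquad
\kappa_{ji}=\sum_{s\in\mathcal S}c(s)(\delta_{ji}-s_{ji})\,s .
\]
On any unitary $W$-module we have $z^*=z$ and $\kappa_{ji}^*=\kappa_{ij}$. In
particular $z$ acts on $E\in\Irr(W)$ by a real number $z(E)$.

The rational Cherednik algebra $\bH=\bH_{0,c}$ is generated by $\C W$ and
elements $x_1,\ldots,x_n,y_1,\ldots,y_n$ with the relations
\begin{equation}\label{rel}
\begin{array}{c}
wx_iw^{-1}=\sum_j w_{ji}x_j,\qquad wy_iw^{-1}=\sum_j\overline{w_{ji}}\,y_j,\\[2mm]
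{}[x_i,x_j]=[y_i,y_j]=0,\qquad [y_j,x_i]=\kappa_{ji}.
\end{array}
\end{equation}
It is graded by $\deg x_i=1$, $\deg y_i=-1$ and $\deg w=0$. We need three facts
from Etingof and Ginzburg~\cite{EG02}, see also~\cite{Go03}:
\begin{itemize}
\item Multiplication gives a linear isomorphism
$S(V)\otimes\C W\otimes S(V^*)\to\bH$.
\item The invariants $S(V)^W$ are central in $\bH$.
\item The algebra $e\bH e$ is commutative, where $e=|W|^{-1}\sum_w w$.
\end{itemize}
The relations show that $\eu=\sum_i x_iy_i+z$ is also central.

For $E\in\Irr(W)$ let the $y_i$ act on $E$ by zero. The induced $\bH$-module
$S(V)\otimes E$ has a unique simple graded quotient $L(E)$. It is
finite-dimensional, because the invariants of positive degree annihilate it. Its
part of degree $0$ is $E$, and this is exactly the space of vectors killed by all
$y_i$. Every finite-dimensional simple graded module is a shift of some $L(E)$.
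Looking at lowest terms we see that the graded $W$-characters of all these shifts
are linearly independent.

By Schur's lemma the centre of $\bH$ acts on $L(E)$ through a character, which
vanishes in non-zero degrees. We write $E\sim E'$ if these characters agree for
$E$ and $E'$. The equivalence classes are the Calogero--Moser families; we just
call them \emph{families}. Since $\eu$ acts on $L(E)$ by $z(E)$, the function
$z$ is constant on families. We write
\[ E\preceq E' \quad\textrm{if}\quad z(E)<z(E') \ \textrm{ or }\ E\sim E', \]
and we use the same notation for families.

\section{Computing with adjoint operators}\label{secAdj}

In this section $M$ is a finite-dimensional graded $\bH$-module. All inner
products on $M$ are assumed to be $W$-invariant and to make the homogeneous
components orthogonal. For an operator $f$ we put $\|f\|^2=\tr(ff^*)$.

\subsection{Balanced inner products}

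The operator
\[ \mu=\sum_i\bigl([x_i^*,x_i]+[y_i^*,y_i]\bigr) \]
is self-adjoint, has degree $0$ and commutes with $W$. We call the inner product
\emph{balanced} if $\mu=0$. The next proposition is standard~\cite{KN79,Ki94}.

\begin{Pro}\label{balanced}
\begin{itemize}
\item[(a)] If $M$ is simple as a graded module, then it has a balanced inner
product.
\item[(b)] If $M$ is balanced, then the orthogonal complement of a graded
submodule is a submodule. In particular $M$ is semisimple.
\item[(c)] A homomorphism of degree $0$ between balanced modules commutes with
all $x_i^*$ and $y_i^*$.
\end{itemize}
\end{Pro}

\begin{Prf}
(a) Start with any inner product. The reductive group $\Gamma$ of automorphisms
of the graded $W$-module $M$ acts by conjugation on tuples of operators. Suppose
that the tuple $(x_i,y_i)$ has a limit under a one-parameter subgroup of
$\Gamma$. Then the weight filtration of this subgroup consists of graded
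submodules, so the subgroup acts by scalars. By the Hilbert--Mumford criterion
the orbit of the tuple is closed.

Hence, after replacing $M$ by an isomorphic module, we may assume that
$\sum_i(\|x_i\|^2+\|y_i\|^2)$ is minimal on the orbit. The derivative of this
function along $\exp(r\mu)\in\Gamma$ at $r=0$ is $-2\tr(\mu^2)$. So $\mu=0$.

(b) Let $\pi$ be the orthogonal projection onto a graded submodule. For
$f\in\{x_i,y_i\}$ we have $f\pi=\pi f\pi$, and therefore
\[ \tr(\pi[f^*,f])=\|f\pi\|^2-\|\pi f\|^2=-\|\pi f(1-\pi)\|^2 . \]
These numbers add up to $\tr(\pi\mu)=0$. So $\pi f(1-\pi)=0$ for all $f$.

(c) The graph of the homomorphism is a submodule of a balanced module. By~(b) it
is stable under the adjoint operators.
\end{Prf}

\subsection{A trace identity}

For any inner product on $M$ we put
\[ P_{ji}=[x_j^*,x_i],\qquad Q_{ji}=[y_j,y_i^*],\qquad R_{ij}=[x_i,y_j^*]. \]
Then $P_{ji}^*=P_{ij}$, $Q_{ji}^*=Q_{ij}$ and $R_{ij}^*=[y_j,x_i^*]$. The
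following identity is the key to the paper.

\begin{Pro}\label{identity}
We have
\[ \sum_{i,j}\|P_{ji}-Q_{ji}\|^2+\sum_{i,j}\|R_{ij}-R_{ji}\|^2=\|\mu\|^2 . \]
So for a balanced inner product $P_{ji}=Q_{ji}$ and $R_{ij}=R_{ji}$ for all $i,j$.
\end{Pro}

\begin{Prf}
Let $P=\sum_iP_{ii}$, $Q=\sum_iQ_{ii}$ and $\kappa=\sum_i\kappa_{ii}$, so that
$\mu=P-Q$. Let $\tau=\sum_{i,j}\tr(R_{ji}^*R_{ij})$, which is real. For any four
operators the Jacobi identity gives
\[
\tr([f_1,f_2][f_3,f_4])=\tr([f_1,f_3][f_2,f_4])-\tr([f_1,f_4][f_2,f_3]).
\]
We apply this five times and sum over $i$ and $j$. We use that the $x_i$ commute,
that the $y_i$ commute, and that
$[x_j^*,y_i^*]=\kappa_{ij}^*=\kappa_{ji}$. The results are as follows.
\[
\begin{array}{l|rcl}
(f_1,f_2,f_3,f_4)&&&\\ \hline
(x_j^*,x_i,x_i^*,x_j)&\sum\tr(P_{ji}P_{ij})&=&\tr(P^2)\\[1mm]
(y_j,y_i^*,y_i,y_j^*)&\sum\tr(Q_{ji}Q_{ij})&=&\tr(Q^2)\\[1mm]
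(y_j,x_i,y_i,x_j)&\sum\tr(\kappa_{ji}\kappa_{ij})&=&\tr(\kappa^2)\\[1mm]
(x_j^*,x_i,y_i,y_j^*)&\sum\tr(P_{ji}Q_{ij})&=&\tr(\kappa^2)-\tau\\[1mm]
(x_i,y_j^*,y_j,x_i^*)&\sum\tr(R_{ij}R_{ij}^*)&=&
\sum\tr(\kappa_{ji}\kappa_{ij})-\tr(PQ)
\end{array}
\]
Hence
\begin{align*}
\textstyle\sum\|P_{ji}-Q_{ji}\|^2&=\tr(P^2)+\tr(Q^2)-2\tr(\kappa^2)+2\tau,\\
\textstyle\sum\|R_{ij}-R_{ji}\|^2&=2\tr(\kappa^2)-2\tr(PQ)-2\tau .
\end{align*}
The sum of the right hand sides is $\tr((P-Q)^2)=\|\mu\|^2$.
\end{Prf}

\subsection{Rotating the generators}

We define
\begin{equation}\label{rot}
X_i=\tfrac12(x_i+y_i^*),\qquad Y_i=\tfrac12(y_i-x_i^*).
\end{equation}
Then $X_i$ has the same degree and the same behaviour under $W$ as $x_i$, and
likewise for $Y_i$ and $y_i$. For $\zeta\in\C$ with $|\zeta|=1$ we put
\[ x_i^\zeta=X_i-\zeta^{-1}Y_i^*,\qquad y_i^\zeta=\zeta Y_i+X_i^* . \]
For $\zeta=1$ these are the original operators $x_i$ and $y_i$.

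\begin{Pro}\label{rotation}
Assume that $M$ is balanced.
\begin{itemize}
\item[(a)] The operators $X_1,\ldots,X_n,Y_1,\ldots,Y_n$ commute with each other.
\item[(b)] The $x_i^\zeta$ and $y_i^\zeta$ define a balanced graded $\bH$-module
$M^\zeta$ on the graded $W$-module $M$.
\end{itemize}
\end{Pro}

\begin{Prf}
(a) We compute
\begin{gather*}
4[X_i,X_j]=R_{ij}-R_{ji},\qquad 4[Y_i,Y_j]=R_{ij}^*-R_{ji}^*,\\
4[Y_j,X_i]=\kappa_{ji}+Q_{ji}-P_{ji}-\kappa_{ij}^* .
\end{gather*}
All of these vanish by Proposition~\ref{identity}.

(b) Using~(a) and its adjoint we get
\begin{align*}
[x_i^\zeta,x_j^\zeta]&=-\zeta^{-1}\bigl([X_i,Y_j^*]+[Y_i^*,X_j]\bigr),\\
[y_i^\zeta,y_j^\zeta]&=\zeta\bigl([Y_i,X_j^*]+[X_i^*,Y_j]\bigr),\\
[y_j^\zeta,x_i^\zeta]&=[X_j^*,X_i]-[Y_j,Y_i^*].
\end{align*}
So the relations~(\ref{rel}) for $\zeta=1$ imply those for all $\zeta$. Finally
\[
[(x_i^\zeta)^*,x_i^\zeta]=[X_i^*,X_i]+[Y_i,Y_i^*]=-[(y_i^\zeta)^*,y_i^\zeta],
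\]
so $M^\zeta$ is balanced.
\end{Prf}

\section{The Lusztig--Shoji algorithm for reflection groups}\label{secAlg}

We work in the $\Q(q,t)$-span of $\Irr(W)$, with the usual scalar product of
characters extended bilinearly. Let
\[ \varphi_q=\sum_i(-q)^i\Lambda^iV,\qquad\textrm{that is}\quad
\varphi_q(w)=\det(1-qw). \]
This section is linear algebra. It defines the functions whose positivity we want
to prove.

\subsection{One parameter}

Let $\Omega$ be the matrix with entries
$\Omega_{E,E'}=\langle\varphi_q^{-1}E,E'\rangle$, the graded multiplicities of
$E'$ in $S(V)\otimes E$. It specializes to the identity matrix at $q=0$, so its
principal minors are non-zero. Hence there is a unique factorization over $\Q(q)$
\begin{equation}\label{LS}
\Omega=(K^-)^{T}\,D\,K^+
\end{equation}
in which $K^\pm_{E,E'}=\delta_{E,E'}$ unless $z(E')<z(E)$, and $D_{E,E'}=0$
unless $z(E')=z(E)$. Computing it is the Lusztig--Shoji algorithm for the order
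given by $z$. A priori the entries of $K^\pm$ are only rational functions.

\begin{Pro}\label{one}
\begin{itemize}
\item[(a)] Suppose that for each $E$ we have a function $k_E$ with coefficients
in $\Z[q]$ such that $k_E-E$ involves only $E'$ with $z(E')<z(E)$, and
$\varphi_qk_E$ involves only $E'\succeq E$. Then
$K^+_{E,E'}=\langle k_E,E'\rangle$, the matrix $D^{-1}$ has entries in $\Z[q]$,
and $D_{E,E'}=0$ unless $E\sim E'$.
\item[(b)] The entry $K^-_{E,E'}$ equals the entry $K^+_{\bar E,\bar E'}$ for the
complex conjugate parameter $\bar c$.
\end{itemize}
\end{Pro}

\begin{Prf}
(a) Let $K$ and $B$ be the matrices whose rows are the coefficients of the $k_E$
and of the $\varphi_qk_E$. Then $B=K\Omega^{-1}$, and $B$ is block triangular in
the direction opposite to $K$. Let $B_0$ be its block diagonal part, which is
supported on pairs $E\sim E'$. Then $\Omega=(B^{-1}B_0)\,B_0^{-1}K$ is the
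factorization~(\ref{LS}).

(b) We have $\Omega_{E',E}=\Omega_{\bar E,\bar E'}$, and $\sum\overline{c(s)}s$
acts on $\bar E$ by $z(E)$. Now transpose~(\ref{LS}) and use uniqueness.
\end{Prf}

\subsection{Two parameters}

For a family $\cF$ let $\cV_\cF$ be the $\Q(q,t)$-space of all $f$ such that
\begin{equation}\label{Mac}
\varphi_qf\textrm{ involves only }E'\succeq\cF,\qquad
\varphi_tf\textrm{ involves only }E'\preceq\cF .
\end{equation}
For the symmetric group in its permutation representation, multiplication by
$\varphi_q$ is the plethystic substitution $f\mapsto f[X(1-q)]$. So these are the
conditions which characterize Macdonald polynomials.

\begin{Pro}\label{two}
Suppose that for each family $\cF$ and each $E\in\cF$ we have $h_E\in\cV_\cF$
with coefficients in $\Z[q,t]$ and with $h_E(0,0)=E$. Then
$\{h_E\mid E\in\cF\}$ is a basis of $\cV_\cF$.
\end{Pro}

\begin{Prf}
The matrices of the $h_E$, of the $\varphi_qh_E$ and of the $\varphi_th_E$ all
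specialize to the identity at $q=t=0$. So they are invertible, and so are their
diagonal blocks.

Let $0\neq f=\sum a_Eh_E\in\cV_\cF$. Among the families which contain some $E$
with $a_E\neq0$, let $\cF'$ be one with minimal value of $z$. The component of
$\varphi_qf$ in the span of $\cF'$ comes only from the $h_E$ with $E\in\cF'$, and
it is non-zero. Hence $\cF'\succeq\cF$. In the same way every such family with
maximal value of $z$ is $\preceq\cF$. So $\cF$ is the only family which occurs.
\end{Prf}

\section{Koszul complexes of Cherednik modules}\label{secKos}

Let $E\in\Irr(W)$ and $C=L(E)\otimes\Lambda V$, with the diagonal action of $W$.
Let $\varepsilon_i$ be exterior multiplication by $v_i$ and $\iota_i$ its
adjoint, so that $\iota_i\varepsilon_j+\varepsilon_j\iota_i=\delta_{ij}$. The
operators
\[ d_x=\sum_ix_i\otimes\iota_i,\qquad d_y=\sum_iy_i\otimes\varepsilon_i \]
commute with $W$ and have square zero.

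\begin{Pro}\label{koszul}
\begin{itemize}
\item[(a)] On $C$ we have $d_xd_y+d_yd_x=z(E)-z$.
\item[(b)] Every constituent $E'$ of the homology of $(C,d_x)$ satisfies
$E'\sim E$.
\end{itemize}
\end{Pro}

\begin{Prf}
(a) The left hand side is
$\sum_ix_iy_i\otimes1+\sum_{i,j}\kappa_{ji}\otimes\varepsilon_j\iota_i$. The
first sum is $z(E)-z\otimes1$, by the action of $\eu$.

For a reflection $s$ the operator
$\sum_{i,j}(\delta_{ji}-s_{ji})\varepsilon_j\iota_i$ is the derivation of
$\Lambda V$ induced by $1-s$. As $s$ has only one eigenvalue different from $1$,
this derivation is equal to $1-s$ on all of $\Lambda V$. So the second sum is
$\sum_sc(s)\,s\otimes(1-s)=z\otimes1-z$.

(b) The homology is $\Tor^{S(V)}_*(\C,L(E))$. Regard the dual of $E'$ as a right
$S(V)\rtimes W$-module on which the $x_i$ act by zero, and let $N$ be the induced
right $\bH$-module. As $\bH$ is free over $S(V)\rtimes W$, the multiplicity space
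of $E'$ in the homology is $\Tor_*^{\bH}(N,L(E))$.

The module $N$ is generated by its part of degree $0$, which is irreducible under
$W$. So central elements of degree $0$ act on $N$ by scalars. They act by the
same scalars on $L(E')$, because
\[ N\otimes_\bH L(E')=\Hom_W\bigl(E',L(E')/\textstyle\sum_i x_iL(E')\bigr)\neq0 . \]
If $\Tor_*^{\bH}(N,L(E))\neq0$, they also act by these scalars on $L(E)$. Hence
$E'\sim E$.
\end{Prf}

\section{Application to Green functions}\label{secApp}

We can now state and prove the main result. It holds for every $W$ and $c$ as in
Section~\ref{secNot}.

\begin{Thm}\label{thm}
For each $E\in\Irr(W)$ the graded $W$-module $L(E)$ has a canonical bigrading
$L(E)=\bigoplus_{a,b\geq0}L^{a,b}$. Its character
\[ H_E(q,t)=\sum_{a,b}L^{a,b}\,q^at^b, \]
which has coefficients in $\N[q,t]$, has the following properties.
\begin{itemize}
\item[(a)] We have $H_E(0,0)=E$, and $H_E(q,q)$ is the graded character of
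$L(E)$.
\item[(b)] For each family $\cF$ the $H_E$ with $E\in\cF$ are a basis of the
space $\cV_\cF$ of solutions of~{\rm(\ref{Mac})}.
\item[(c)] If $\cF=\{E\}$, then $H_E(1,1)$ is the regular character of $W$. So
there is a unique solution of~{\rm(\ref{Mac})} in which the trivial character has
coefficient $1$, and all its coefficients lie in $\N[q^{\pm1},t^{\pm1}]$.
\item[(d)] We have $H_E(q,0)=\sum_{E'}K^+_{E,E'}E'$. This is the character of the
largest graded quotient $K_E$ of the $S(V)\rtimes W$-module $S(V)\otimes E$ whose
constituents $E'$ in positive degrees all satisfy $z(E')<z(E)$. The modules
$\Tor^{S(V)}_i(\C,K_E)$ involve only characters $E'\succeq E$.
\item[(e)] In the Lusztig--Shoji factorization~{\rm(\ref{LS})} the entries of
$K^+$ and $K^-$ lie in $\N[q]$, those of $D^{-1}$ lie in $\Z[q]$, and
$D_{E,E'}=0$ unless $E\sim E'$.
\end{itemize}
\end{Thm}

For the proof we fix $E$ and write $L=L(E)$ and $\lambda=z(E)$.

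\medskip
\textbf{Step (1).}
By Proposition~\ref{balanced}(a) we can choose a balanced inner product on $L$.
By part~(c) of that proposition, applied to the identity map, the adjoints
$x_i^*$ and $y_i^*$ do not depend on this choice. So the operators $X_i,Y_i$
of~(\ref{rot}) are canonical. They commute by Proposition~\ref{rotation}(a).

Let $\zeta$ have absolute value $1$ and infinite order. The module $L^\zeta$ of
Proposition~\ref{rotation}(b) is balanced, hence semisimple. It has the same
graded $W$-character as $L$. By the linear independence noted in
Section~\ref{secNot} there is an isomorphism of graded modules
$g:L\to L^\zeta$. It acts on the part $E$ of degree $0$ by a scalar, which we
normalize to $1$.

By Proposition~\ref{balanced}(c) the map $g$ also intertwines the adjoints.
Inserting this in~(\ref{rot}) we find that $g$ commutes with all $X_i$ and
$X_i^*$, and that
\begin{equation}\label{circle}
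gY_ig^{-1}=\zeta Y_i,\qquad gY_i^*g^{-1}=\zeta^{-1}Y_i^* .
\end{equation}

\textbf{Step (2).}
Let $L^{a,b}$ be spanned by the images of $E$ under all products, in any order,
of $a$ operators $X_i$ and $b$ operators $Y_j^*$. It is a $W$-submodule of degree
$a+b$ on which $g$ acts by $\zeta^{-b}$. These subspaces span $L$, because $L$ is
generated from $E$ by the $x_i=X_i-Y_i^*$. As $\zeta$ has infinite order, their
sum is direct, and $L^{a,b}$ is the full $\zeta^{-b}$-eigenspace of $g$ in degree
$a+b$. So by Step~(1) the operators
\[ X_i,\quad X_i^*,\quad Y_i,\quad Y_i^*\qquad\textrm{have bidegrees}\qquad
(1,0),\quad(-1,0),\quad(0,-1),\quad(0,1). \]
This defines the bigrading and proves~(a).

\medskip
\textbf{Step (3).}
On $C=L\otimes\Lambda V$ we consider
\[ d=\sum_iX_i\otimes\iota_i,\qquad \partial=\sum_iY_i\otimes\varepsilon_i . \]
They commute with $W$, and $d^2=\partial^2=0$ by Step~(1). Their Laplacians
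$\Delta_d=dd^*+d^*d$ and $\Delta_\partial=\partial\partial^*+\partial^*\partial$
are positive semidefinite. The kernel of each Laplacian is isomorphic, as a
$W$-module, to the homology of the corresponding complex.

We have $d_x=d-\partial^*$ and $d_y=\partial+d^*$. So
Proposition~\ref{koszul}(a) says that
\[
(d\partial+\partial d)+(\Delta_d-\Delta_\partial)-(d^*\partial^*+\partial^*d^*)
=\lambda-z .
\]
The three terms on the left change the degree $b$ on $L$ by $-1$, $0$ and $1$,
while the right hand side preserves it. Therefore
\begin{equation}\label{lap}
\Delta_d-\Delta_\partial=\lambda-z\qquad\textrm{on }C .
\end{equation}

\textbf{Step (4).}
We consider~(\ref{lap}) on the isotypic component of $E'\in\Irr(W)$.
\begin{itemize}
\item If $z(E')<\lambda$, then $\Delta_d$ is positive definite. So $E'$ does not
occur in the homology of $d$.
\item If $z(E')>\lambda$, then $\Delta_\partial$ is positive definite. So $E'$
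does not occur in the homology of $\partial$.
\item If $z(E')=\lambda$, then $\Delta_d=\Delta_\partial$. A vector in their
common kernel is killed by $d,d^*,\partial,\partial^*$, and hence by $d_x$ and
$d_x^*$. If it is non-zero, it gives a non-zero class in the homology of $d_x$.
Then $E'\sim E$ by Proposition~\ref{koszul}(b).
\end{itemize}
So the homology of $d$ involves only $E'\succeq E$, and that of $\partial$ only
$E'\preceq E$.

If we give $V\subset\Lambda V$ the bidegree $(1,0)$, then $d$ preserves bidegrees
and the Euler characteristic of $(C,d)$ is $\varphi_qH_E$. If we give it the
bidegree $(0,1)$, then $\partial$ preserves bidegrees and the Euler
characteristic of $(C,\partial)$ is $\varphi_tH_E$. Hence $H_E$
satisfies~(\ref{Mac}), and (b) follows from Proposition~\ref{two}.

\medskip
\textbf{Step (5).}
Assume that $\{E\}$ is a family. Setting $t=q$ in~(\ref{Mac}) we get
$\varphi_qH_E(q,q)=f(q)E$ for a polynomial $f$. Evaluation at $w=1$ shows that
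$f$ vanishes to order $n$ at $q=1$. For $w\neq1$ the polynomial $\det(1-qw)$
vanishes there to smaller order, so $H_E(1,1)$ vanishes at $w$. Thus $L$ is a
multiple of the regular representation.

In particular $eL\neq0$. It is a finite-dimensional simple graded module for the
commutative algebra $e\bH e$, so it has dimension one. Hence $L$ is the regular
representation, and the coefficient of the trivial character in $H_E$ is a
monomial. This proves~(c).

\medskip
\textbf{Step (6).}
Let $K=\bigoplus_aL^{a,0}$. It is stable under the $X_i$ and $X_i^*$ and it is
killed by the $Y_i$. We regard it as an $S(V)\rtimes W$-module through the $X_i$.
It is generated by $E$, by Step~(2). On $K\otimes\Lambda^0V$
equation~(\ref{lap}) reads
\[ \sum_iX_iX_i^*=\lambda-z . \]
So all constituents of $K$ have $z(E')\leq\lambda$. A vector $v\in K$ with
$zv=\lambda v$ is killed by all $X_i^*$, hence by all $y_i=Y_i+X_i^*$, and so it
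has degree $0$. Therefore all constituents of $K$ in positive degrees have
$z(E')<\lambda$.

The Koszul complex of $K$ is a direct summand of $(C,d)$. By Step~(4) the modules
$\Tor_i^{S(V)}(\C,K)$ involve only $E'\succeq E$.

It follows that there is a surjection $K_E\to K$ which is bijective in degree
$0$. Let $J$ be its kernel. Then $J/VJ$ is a quotient of $\Tor_1^{S(V)}(\C,K)$,
so its constituents have $z(E')\geq\lambda$. It is also a subquotient of the part
of positive degree of $K_E$, so they have $z(E')<\lambda$. Hence $J/VJ=0$, and
$J=0$ by Nakayama's lemma. Thus $K=K_E$.

\medskip
\textbf{Step (7).}
By Step~(6) the functions $k_E=H_E(q,0)$ satisfy the assumptions of
Proposition~\ref{one}(a). This gives~(d) and the statements on $K^+$ and $D$
in~(e). For $K^-$ we apply the same result to the parameter $\bar c$ and use
Proposition~\ref{one}(b). The theorem is proved. \hfill$\Box$

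\medskip
\textbf{Remarks.}
Let $W=S_n$, $V=\C^n$ and $c=1$. All families are singletons~\cite{EG02,Go03},
and $z(\chi^\mu)$ is the sum of the contents of $\mu$, which increases strictly
in the dominance order. By~\cite[VI.8]{Ma95} the function
$\sum_\lambda K_{\lambda\mu}(q,t)\chi^\lambda$ satisfies~(\ref{Mac}) and its
trivial coefficient is a monomial. So it equals $H_{\chi^\mu}$ up to a monomial.
Neither function vanishes or has a pole along $q=0$ or $t=0$, so they are equal.
This recovers Haiman's theorem that $K_{\lambda\mu}(q,t)\in\N[q,t]$. Our argument
does not identify the modules with the Garsia--Haiman modules.

For a dihedral group of order at least $6$ and $c=-1$ the theorem can be checked
by hand. Here $z$ takes three values, with the trivial character at the bottom
and $\sgn$ at the top. The spaces $\cV_\cF$ for the middle value are together
spanned by
\[ (1+qt)\,V+q\cdot1+t\cdot\sgn \]
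and the irreducible characters other than $1$, $V$ and $\sgn$.

Now let $W$ be the Weyl group of a split group $\bG$ of rank $n$, let $c=-1$, and
let $q$ be a prime power. Put $R_E=|W|^{-1}\sum_wE(w)Q_w$, where the $Q_w$ are
the Green functions of $G(q)$, extended by zero. By their orthogonality
relations~\cite{DL76} the Gram matrix of the $R_E$ is $q^{-n}\Omega(q^{-1})$ in
every characteristic. Define class functions $Z_E$ by
$R_{E'}=\sum_EK^+_{E,E'}(q^{-1})Z_E$. Then
\[ Q_w=\sum_E H_E(q^{-1},0)(w)\,Z_E , \]
and the Gram matrix of the $Z_E$ is $q^{-n}D(q^{-1})$. So the $Z_E$ for different
families are orthogonal. For $E_8$, as for every type, this is an expansion of the
Green functions in terms of characters of graded $W$-modules which do not depend
on the characteristic. In general it is not the expansion by unipotent classes
which is determined in~\cite{Lue24}. Since $W$ was allowed to be any finite
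linear group, the theorem also applies to the extension of a Weyl group by a
diagram automorphism, with $c$ extended by zero.

Two points are left open. For a Weyl group and $c=-1$ the number $z(E)$ is, up to
a constant, the sum of Lusztig's invariants $a_E$ and $A_E$. Geck and Malle order
the families by $a_E$ alone, and we do not prove that the two orders lead to the
same matrices. Also, we do not prove the conjecture of Gordon and
Martino~\cite{GoM09} that for Coxeter groups the families used here are
Lusztig's families. Neither point affects Theorem~\ref{thm}: the
factorization~(\ref{LS}) is defined from the character table of $W$ and the
numbers $z(E)$ alone.

\begin{thebibliography}{GoM09}

\bibitem[Be09]{Be09}
G.~Bellamy, On singular Calogero--Moser spaces,
\emph{Bull. Lond. Math. Soc.} 41 (2009), 315--326.

\bibitem[BF14]{BF14}
R.~Bezrukavnikov and M.~Finkelberg, Wreath Macdonald polynomials and the
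categorical McKay correspondence (with an appendix by V.~Vologodsky),
\emph{Camb. J. Math.} 2 (2014), 163--190.

\bibitem[Ci16]{Ci16}
D.~Ciubotaru, Dirac cohomology for symplectic reflection algebras,
\emph{Selecta Math.} 22 (2016), 111--144.

\bibitem[DL76]{DL76}
P.~Deligne and G.~Lusztig, Representations of reductive groups over finite
fields, \emph{Ann. of Math.} 103 (1976), 103--161.

\bibitem[EG02]{EG02}
P.~Etingof and V.~Ginzburg, Symplectic reflection algebras, Calogero--Moser
space, and deformed Harish-Chandra homomorphism,
\emph{Invent. Math.} 147 (2002), 243--348.

\bibitem[FI18]{FI18}
M.~Finkelberg and A.~Ionov, Kostka--Shoji polynomials and Lusztig's convolution
diagram, \emph{Bull. Inst. Math. Acad. Sin.} 13 (2018), 31--42.

\bibitem[GM99]{GM99}
M.~Geck and G.~Malle, On special pieces in the unipotent variety,
\emph{Experiment. Math.} 8 (1999), 281--290.

\bibitem[Go03]{Go03}
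I.~Gordon, Baby Verma modules for rational Cherednik algebras,
\emph{Bull. Lond. Math. Soc.} 35 (2003), 321--336.

\bibitem[Go08]{Go08}
I.~Gordon, Quiver varieties, category $\mathcal O$ for rational Cherednik
algebras, and Hecke algebras, \emph{Int. Math. Res. Pap.} (2008), rpn006.

\bibitem[GoM09]{GoM09}
I.~Gordon and M.~Martino, Calogero--Moser space, restricted rational Cherednik
algebras and two-sided cells, \emph{Math. Res. Lett.} 16 (2009), 255--262.

\bibitem[Ha01]{Ha01}
M.~Haiman, Hilbert schemes, polygraphs and the Macdonald positivity conjecture,
\emph{J. Amer. Math. Soc.} 14 (2001), 941--1006.

\bibitem[Ka15]{Ka15}
S.~Kato, A homological study of Green polynomials,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015), 1035--1074.

\bibitem[KN79]{KN79}
G.~Kempf and L.~Ness, The length of vectors in representation spaces, in
\emph{Algebraic Geometry}, Lecture Notes in Math. 732, Springer, 1979, 233--243.

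\bibitem[Ki94]{Ki94}
A.~D.~King, Moduli of representations of finite-dimensional algebras,
\emph{Quart. J. Math.} 45 (1994), 515--530.

\bibitem[Lo21]{Lo21}
I.~Losev, Derived equivalences for symplectic reflection algebras,
\emph{Int. Math. Res. Not.} (2021), 442--472.

\bibitem[L\"u24]{Lue24}
F.~L\"ubeck, Green functions in small characteristic, arXiv preprint, March 2024.

\bibitem[LSh24]{LSh24}
F.~L\"ubeck and T.~Shoji, Generalized Green functions and unipotent classes for
finite reductive groups, IV, arXiv:2408.16960.

\bibitem[Lu86]{CSV}
G.~Lusztig, Character sheaves V, \emph{Adv. Math.} 61 (1986), 103--155.

\bibitem[Ma95]{Ma95}
I.~G.~Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed.,
Oxford University Press, 1995.

\bibitem[Sh00]{Sh00}
T.~Shoji, Green functions and a conjecture of Geck and Malle,
\emph{Beitr\"age Algebra Geom.} 41 (2000), 115--140.

\bibitem[Sh01]{Sh01}
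T.~Shoji, Green functions associated to complex reflection groups,
\emph{J. Algebra} 245 (2001), 650--694.

\bibitem[Sh03]{Sh03}
T.~Shoji, Macdonald functions associated to complex reflection groups,
\emph{J. Algebra} 260 (2003), 426--448.

\bibitem[Si92]{Si92}
C.~Simpson, Higgs bundles and local systems,
\emph{Publ. Math. IH\'ES} 75 (1992), 5--95.

\bibitem[Ve96]{Ve96}
M.~Verbitsky, Hyperholomorphic bundles over a hyper-K\"ahler manifold,
\emph{J. Algebraic Geom.} 5 (1996), 633--669.

\end{thebibliography}

\end{document}
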